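\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rS}{{\rm S}}
\newcommand{\rH}{{\rm H}}
\newcommand{\tH}{\widetilde{\rm H}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand\CH{\operatorname{CH}}
\newcommand\NS{\operatorname{NS}}
\newcommand\SO{\operatorname{SO}}
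\newcommand\Sym{\operatorname{Sym}}
\newcommand\End{\operatorname{End}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\id{\operatorname{id}}

\begin{document}

\title[A B\'ezout theorem for varieties of $K3^{[n]}$-type]
{A B\'ezout theorem for varieties of $K3^{[n]}$-type and the Beauville--Voisin filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any projective variety of $K3^{[n]}$-type, two subvarieties of complementary dimension either meet or are joined by a chain of rational curves of bounded degree. It follows that all constant cycle Lagrangian subvarieties carry the same $0$-cycle, as predicted by Voisin. We also show that the fixed surface of every smooth double EPW sextic meets every surface.
\end{abstract}

\maketitle

\section{Introduction}
An irreducible holomorphic symplectic (IHS) variety is of $K3^{[n]}$-type if it is a deformation of the Hilbert scheme of $n$ points on a K3 surface. In this paper $n\geq 2$, IHS varieties are projective over $\CC$, and subvarieties are closed and irreducible.

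Let $M$ be an IHS variety of dimension $2n$. For $x\in M$, let $O_x$ be the set of points rationally equivalent to $x$. It is a countable union of subvarieties of dimension at most $n$. A subvariety contained in some $O_x$ is called a constant cycle subvariety, and a \emph{constant cycle Lagrangian} if its dimension is $n$. With the indexing of \cite{SY,Zh}, the Beauville--Voisin filtration is
\[
\rS_iM=\{x\in M\mid \dim O_x\geq n-i\},\qquad
\rS_i\CH_0(M)=\langle [x]\mid x\in \rS_iM\rangle .
\]
Voisin \cite{Vo3} conjectured that $\dim \rS_iM=n+i$ and that this filtration is opposite to the Bloch--Beilinson filtration. The second conjecture predicts that the points of all constant cycle Lagrangians have one and the same class.

For double EPW sextics, Zhang \cite[Theorem 1.1]{Zh} proved two statements. The fixed locus $Z$ of the covering involution of a general member is a constant cycle surface. On a very general member every other constant cycle surface meets $Z$, so the prediction holds there. The proof of the second statement compares cones in a two-dimensional space of $2$-cycles. Earlier, Voisin \cite[Section 3]{Vo3} had deduced the prediction from the existence of a connected constant cycle Lagrangian with a suitable cohomology class. It is also known for Hilbert schemes of K3 surfaces \cite{Vo2}, for moduli spaces of stable objects on twisted K3 surfaces \cite[Theorem 1.4]{CLZZ}, and for double EPW quartics \cite[Proposition 5.4]{Maz}. The analogous statement for uniruled divisors is in \cite{CMP,SY}. The first statement of Zhang has been extended to other involutions in \cite{LYZ,Maz}.

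We extend the second statement. In general two constant cycle Lagrangians need not meet: two disjoint smooth rational curves on a K3 surface $S$ give disjoint copies of $\PP^n$ in $S^{[n]}$. Our main result says that rational curves always make up for the missing intersection. It holds for arbitrary subvarieties and in every Picard rank (Theorem \ref{bezout}).

\begin{theorem}\label{main1}
Let $M$ be an IHS variety of $K3^{[n]}$-type with an ample class $h$. There is an integer $\ell$ such that every subvariety of $M\times M$ of dimension at least $2n$ contains a pair $(x,y)$ in which $x=y$, or $x$ and $y$ are joined by a connected chain of rational curves of total degree at most $\ell$.

In particular, any two subvarieties $V,V'\subset M$ with
\[
\dim V+\dim V'\geq 2n
\]
meet or are joined by such a chain. The bound $2n$ cannot be lowered, even if one only asks for rationally equivalent points on $V$ and $V'$.
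\end{theorem}

This settles Voisin's prediction for all varieties of $K3^{[n]}$-type and gives a description of every piece of the filtration (Section \ref{filtration}).

\begin{theorem}\label{main2}
Let $M$ be an IHS variety of $K3^{[n]}$-type and let $0\leq i\leq n$.
\begin{enumerate}
\item A point $x$ lies in $\rS_iM$ if and only if $O_x$ meets every subvariety of dimension $n+i$.
\item If $Y\subset \rS_iM$ is any subvariety of dimension $n+i$, then $\rS_iM=\bigcup_{y\in Y}O_y$. Hence $\rS_i\CH_0(M)$ is the image of $\CH_0(Y)$.
\item All points on all constant cycle Lagrangians of $M$ have the same class in $\CH_0(M)$.
\item If $M$ contains a constant cycle Lagrangian, then some finite union of constant cycle Lagrangians meets every subvariety of dimension $n$.
\end{enumerate}
\end{theorem}

On a double EPW sextic, the single surface $Z$ already has the property in (4). By a separate and elementary argument we remove the hypothesis ``very general'' from Zhang's theorem (Section \ref{EPW}).

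\begin{theorem}\label{main3}
On every smooth double EPW sextic, the fixed locus $Z$ of the covering involution is a constant cycle surface which meets every surface.
\end{theorem}

The constant cycle property here follows from \cite{Zh} by specialization; the new part is the intersection statement.

To prove Theorem \ref{main1}, we construct a cycle on $M\times M$ which is supported on pairs of points joined by rational curves, and which has positive degree on every subvariety of dimension $2n$. It is a combination of compositions of reduced two-point Gromov--Witten classes. Reduced Gromov--Witten invariants were used by Oberdieck, Shen and Yin \cite{OSY} to produce uniruled divisors. Our main external input is Oberdieck's work \cite{Ob1,Ob2,Ob3} on their modularity and multiple covers, and this is where the deformation type enters. We do not treat the other deformation types, and we do not prove the existence conjecture $\dim \rS_iM=n+i$.

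\section{Notation}
Until Section \ref{EPW}, $M$ is an IHS variety of $K3^{[n]}$-type with symplectic form $\sigma$ and ample class $h$. Cohomology has complex coefficients unless stated otherwise. It vanishes in odd degrees.
\begin{itemize}
\item $(\ ,\ )$ is the Beauville--Bogomolov form. We use it to view $\rH_2(M,\ZZ)$ inside $\rH^2(M)$. The span of the divisor classes is $\NS\subset \rH^2(M)$, and $\rH^2_{\rm tr}=\NS^\perp$.
\item For $x\in \rH^{2k}(M)$ we put $x^\vee=(-1)^kx$. The Mukai pairing on $\rH^*(M)$ is $(x,y)_M=\int_M x^\vee y$.
\item $\cE=\rH^*(M\times M)$ is identified with $\End \rH^*(M)$, by letting $x\otimes y$ act as $z\mapsto (\int_M xz)\,y$. We put $\langle \Gamma,\Gamma'\rangle=\Tr(\Gamma\circ\Gamma')$. If $\Gamma$ is symmetric, this is the intersection number of $\Gamma$ and $\Gamma'$.
\item $R_\ell\subset M\times M$ is the union of the diagonal and the images of the spaces of stable maps $\overline{M}_{0,2}(M,\beta)$ with $0<h\cdot\beta\leq \ell$. It is closed, and $[x]=[y]$ in $\CH_0(M)$ for $(x,y)\in R_\ell$.
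\item $\cR\subset \rH^{4n}(M\times M)$ is the span of the classes of the $2n$-dimensional subvarieties contained in some $R_\ell$. It is a subalgebra of $\cE$. Indeed, by refined intersection and gluing of stable maps, the composition of cycles supported on $R_\ell$ and $R_{\ell'}$ is represented by a cycle supported on $R_{\ell+\ell'}$.
\end{itemize}

\section{Preliminaries}

\subsection{The Looijenga--Lunts--Verbitsky algebra}
We recall some results of \cite{LL,Ve2}, in the form given in \cite[Section 3]{Ta}. Let
\[
\tH=\CC e\oplus \rH^2(M)\oplus \CC f,
\]
where $e,f$ are isotropic, orthogonal to $\rH^2(M)$, and $(e,f)=-1$. The group $G=\SO(\tH)$ and its Lie algebra $\fg=\bigwedge^2\tH$ act on $\rH^*(M)$ and preserve the Mukai pairing. Cup product with $\lambda\in \rH^2(M)$ is the action of the element $L_\lambda\in\fg$ given by
\[
L_\lambda e=\lambda,\qquad L_\lambda\lambda'=(\lambda,\lambda')f\quad(\lambda'\in\rH^2(M)),\qquad L_\lambda f=0 .
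\]
The element $D\in \fg$ with $De=-e$, $Df=f$ and $D\lambda'=0$ acts on $\rH^{2k}(M)$ by $k-n$.

We let $G$ act on $\cE$ by conjugation, which preserves $\langle\ ,\ \rangle$. For $g\in\fg$ of cohomological degree $2k$, we have
\begin{equation}\label{adjoint}
[g,x\otimes y]=x\otimes gy+(-1)^k gx\otimes y .
\end{equation}

\begin{lemma}\label{sl2}
Let $P\subset \rH^2(M)$ be a nonzero nondegenerate subspace. Suppose that a vector in a finite-dimensional representation of $G$ is killed by $D$ and by $L_\lambda$ for all $\lambda\in P$. Then it is fixed by $\SO(\CC e\oplus P\oplus\CC f)$.
\end{lemma}
\begin{proof}
For non-isotropic $\lambda\in P$, the elements $L_\lambda$, $2D$ and a multiple of $e\wedge\lambda$ form an $\mathfrak{sl}_2$-triple. A highest weight vector of weight $0$ is killed by the whole triple. These triples generate $\mathfrak{so}(\CC e\oplus P\oplus\CC f)$.
\end{proof}

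Give $\Sym^j\tH$ the form with $(a^j,b^j)=(a,b)^j$. Let $\cH_j\subset\Sym^j\tH$ be the span of the powers $\gamma^j$ of isotropic vectors. For $\beta\in\tH$, let $z_j(\beta)$ be the orthogonal projection of $\beta^j$ to $\cH_j$. We use the following standard facts on spherical harmonics \cite{GW}.

The $\cH_j$ are pairwise non-isomorphic irreducible representations of $G$. The map sending $w$ to the function $\gamma\mapsto (w,\gamma^j)$ identifies $\cH_j$ with the harmonic polynomials of degree $j$ on $\tH$. Let $(\beta,\beta)\neq 0$, and let $G_\beta=\SO(\beta^\perp)$ be the stabilizer of $\beta$. The $\cH_j$ are the only irreducible representations of $G$ with a nonzero $G_\beta$-invariant vector, and
\begin{equation}\label{zonal}
\cH_j^{G_\beta}=\CC z_j(\beta),\qquad (z_j(\beta),z_j(\beta))\neq 0 .
\end{equation}

There is an equivariant embedding $\mu:\cH_n\to \rH^*(M)$ with $\mu(e^n)=1$. Its image is the subring generated by $\rH^2(M)$. An isotropic vector $\gamma=te+\lambda+t'f$ with $t\neq0$ equals $t\exp(L_{\lambda/t})e$, so
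\begin{equation}\label{exp}
\mu(\gamma^n)=t^n\exp(\lambda/t).
\end{equation}
For isotropic $\lambda\in\rH^2(M)$, applying $L_\lambda^n$ to $e^n$ gives $\mu(\lambda^n)=\lambda^n/n!$. The Mukai pairing pulls back to a nonzero multiple of the form on $\cH_n$, because $(1,h^{2n})_M\neq0$. We therefore regard $\End(\cH_n)$ as a subspace of $\cE$, extending endomorphisms by zero on $\mu(\cH_n)^\perp$.

The inclusion $\cH_{2n}\subset \cH_n\otimes\cH_n$ defines an equivariant embedding
\begin{equation}\label{kappa}
\kappa:\cH_{2n}\to \End(\cH_n)\subset\cE,\qquad
\kappa(\gamma^{2n})=\mu(\gamma^n)^\vee\otimes\mu(\gamma^n)\quad\text{for isotropic }\gamma.
\end{equation}
Up to a nonzero constant independent of $\gamma$, the endomorphism $\kappa(\gamma^{2n})$ of $\cH_n$ is $w\mapsto(\gamma^n,w)\gamma^n$.

Put $\tH_{\rm tr}=\CC e\oplus \rH^2_{\rm tr}\oplus\CC f$ and $K=\SO(\tH_{\rm tr})$. Thus $\tH=\NS\oplus\tH_{\rm tr}$.

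\begin{lemma}\label{span}
The space $\cH_j^K$ is spanned by the vectors $z_j(\beta)$, where $\beta\in\rH_2(M,\ZZ)$ is primitive and is a positive multiple of an ample class.
\end{lemma}
\begin{proof}
These vectors lie in $\cH_j^K$, and the form on $\cH_j^K$ is nondegenerate since $K$ is reductive. Let $w\in\cH_j^K$ be orthogonal to all of them. The harmonic polynomial $P(\gamma)=(w,\gamma^j)$ vanishes on all ample classes, hence on $\NS$. By $K$-invariance,
\[
P(\xi+\eta)=\sum_k P_k(\xi)\,(\eta,\eta)^k\qquad(\xi\in\NS,\ \eta\in\tH_{\rm tr}),
\]
with $P_0=0$. Harmonicity gives
\[
\nabla^2P_k+2(k+1)(2k+\dim\tH_{\rm tr})P_{k+1}=0,
\]
where $\nabla^2$ is the Laplacian of $\NS$. So every $P_k$ vanishes and $w=0$.
\end{proof}

\subsection{Reduced Gromov--Witten classes}
For a nonzero Hodge class $\beta\in\rH_2(M,\ZZ)$, the space $\overline M_{0,2}(M,\beta)$ carries a reduced virtual cycle of dimension $2n$. Its push-forward to $M\times M$ is a symmetric class
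\[
\Omega_\beta\in\cR .
\]
This class is invariant under deformations of $M$ along which $\beta$ stays a Hodge class. We write $\langle x_1,\dots,x_k\rangle_\beta$ for reduced genus $0$ invariants and $\psi$ for the cotangent class at a marking. Thus $\langle x,y\rangle_\beta=\langle\Omega_\beta,x\otimes y\rangle$. See \cite{Ob1,Ob2,OSY} for the basic properties of these invariants.

\begin{lemma}\label{invariance}
For $\lambda\in\rH^2(M)$ and $x,y\in\rH^*(M)$, we have
\begin{equation}\label{divisor}
\langle x,\lambda y\rangle_\beta-\langle \lambda x,y\rangle_\beta=(\lambda,\beta)\langle \psi x,y\rangle_\beta .
\end{equation}
If $(\beta,\beta)\neq0$, then $\Omega_\beta$ is fixed by $G_\beta$.
\end{lemma}
\begin{proof}
The relation is standard. By the divisor equation,
\[
\langle\psi x,y,\lambda\rangle_\beta=(\lambda,\beta)\langle\psi x,y\rangle_\beta+\langle\lambda x,y\rangle_\beta .
\]
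On $\overline M_{0,3}(M,\beta)$, the class $\psi$ at the first marking is the boundary divisor separating that marking from the other two. On this divisor the reduced class splits into products of a reduced and an ordinary virtual class, and the ordinary class vanishes in nonzero degree. Hence $\langle\psi x,y,\lambda\rangle_\beta=\langle x,\lambda y\rangle_\beta$, which gives \eqref{divisor}.

It follows that $\Omega_\beta$ commutes with $L_\lambda$ when $(\lambda,\beta)=0$. It preserves degrees, so it also commutes with $D$. Now apply Lemma \ref{sl2}.
\end{proof}

Let $S$ be an elliptic K3 surface with a section, and take $M=S^{[n]}$ for the rest of this subsection. Let $F$ be the fibre class, let $W$ be the sum of $F$ and the class of the section, and let $C$ be the exceptional curve class. Then $W$ and $F$ are isotropic and orthogonal to $C$, and
\[
(W,F)=1,\qquad (C,C)=-\frac1{2n-2}.
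\]
Define $D'\in\fg$ by $D'W=W$, $D'F=-F$ and $D'=0$ on $\{W,F\}^\perp$. For $m\geq1$ put $t_m=m^{-D'}\in G$. Consider the series
\[
\lla\cdots\rra=\sum_{d\geq-1}\sum_{r\in\ZZ}\langle\cdots\rangle_{W+dF+rC}\,q^d(-p)^r ,
\]
and define a linear map $\Phi$ on $\cE$ by $\Phi(x\otimes y)=\lla x,y\rra$. We also need
\[
\Delta=q\prod_{k\geq1}(1-q^k)^{24},\qquad
\Theta=(p^{1/2}-p^{-1/2})\prod_{k\geq1}\frac{(1-pq^k)(1-p^{-1}q^k)}{(1-q^k)^2}.
\]
The algebra of quasi-Jacobi forms has two anomaly operators $\frac{d}{dG_2}$ and $\frac{d}{d\mathsf A}$. Their common kernel is the algebra of weak Jacobi forms \cite[Sections 1.5 and 2]{Ob2}.

The next theorem is the case of genus $0$ with two markings of \cite[Theorems 1.2 and 1.3, Example 1.5]{Ob2}. Part (3) was proved in \cite{Ob3}, and part (4) in \cite{Ob1}.

\begin{theorem}[Oberdieck]\label{oberdieck}
Let $\Gamma\in\rH^{4n}(M\times M)$.
\begin{enumerate}
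\item If $[D',\Gamma]=k\Gamma$, then $\Delta\cdot\Phi(\Gamma)$ is a quasi-Jacobi form of weight $k+2$ and index $n-1$.
\item We have $\frac{d}{d\mathsf A}\Phi(\Gamma)=\Phi([T_\delta,\Gamma])$ and
\begin{align*}
\frac{d}{dG_2}\Phi(x\otimes y)={}&2\lla U(xy)\rra-2\lla\psi\, Ux,y\rra-2\lla x,\psi\, Uy\rra\\
&-\sum_a\Phi\big([T_{\alpha_a},[T_{\alpha^a},x\otimes y]]\big).
\end{align*}
Here, up to sign conventions, $U=e\wedge F$ and $T_\alpha=\alpha\wedge F$ in $\fg$. The class $\delta$ is half the exceptional divisor, and $\alpha_a,\alpha^a$ are dual bases of $\{W,F\}^\perp\subset\rH^2(S)$.
\item Let $\beta=W+dF+rC$ and $\beta_k=W+k^2dF+krC$. For $m\geq 1$,
\[
(-1)^{mr}\langle\Omega_{m\beta},\Gamma\rangle
=\sum_{k\mid m}\frac km\,(-1)^{kr}\langle\Omega_{\beta_k},t_k\cdot\Gamma\rangle .
\]
\item $\Phi(F^n\otimes F^n)=(-1)^{n-1}\Theta^{2n-2}/\Delta$.
\end{enumerate}
\end{theorem}

We only need the following consequence of (1) and (2); compare \cite[Corollary 1.6]{Ob2}.

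\begin{corollary}\label{jacobi}
Let $u:\cH_j\to\cE$ be $G$-equivariant, with $\Tr u(F^j)=0$. Then $\Delta\cdot\Phi(u(F^j))$ is a weak Jacobi form of weight $2-j$ and index $n-1$.
\end{corollary}
\begin{proof}
Put $\Gamma=u(F^j)$. The elements $D$, $U$ and $T_\alpha$ kill $F\in\tH$, so they commute with $\Gamma$. In particular $\Gamma\in \rH^{4n}(M\times M)$. Also $[D',\Gamma]=-j\Gamma$. It remains to show that the first three terms of the formula for $\frac d{dG_2}$ contribute zero for $\Gamma$.

For $x\otimes y$ of degree $4n$, the product $xy$ is $\Tr(x\otimes y)$ times the class of a point. So the first term contributes a multiple of $\Tr\Gamma=0$. Since $(F,W+dF+rC)=1$, formulas \eqref{divisor} and \eqref{adjoint} give
\[
\lla\psi\, Ux,y\rra+\lla x,\psi\, Uy\rra=-\Phi\big([L_F,[U,x\otimes y]]\big).
\]
So the other two terms contribute $2\Phi([L_F,[U,\Gamma]])=0$.
\end{proof}

\subsection{Coefficients of Jacobi forms}
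If $M$ has Picard rank one, the only curve classes are the multiples of a single class. The next lemma shows that these suffice to separate Jacobi forms of different weights.

\begin{lemma}\label{bessel}
Let $N\geq1$. For finitely many $j\geq0$, let $\phi_j=\sum c_j(d,r)q^dp^r$ be such that $\Delta\phi_j$ is a weak Jacobi form of weight $2-j$ and index $N$. Suppose that for some integers $d,r$ with $4Nd>r^2$ we have
\[
\sum_j m^jc_j(m^2d,mr)=0\qquad\text{for all }m\geq1 .
\]
Then $c_j(-1,N)=0$ for every $j$.
\end{lemma}
\begin{proof}
By the theta decomposition \cite[Section 5]{EZ}, the series
\[
\sum_{a\geq -1}c_j(a,b)\,q^{a-b^2/4N},\qquad -N<b\leq N,
\]
are the components of a weakly holomorphic modular form of weight $1-\nu_j$ for a Weil representation, where $\nu_j=j+\frac{23}{2}$. The largest possible pole order is $y=1+N/4$. It occurs only in the component $b=N$, with coefficient $c_j(-1,N)$.

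We apply Rademacher's formula for forms of negative weight \cite[Section 1.3]{Br}, \cite[Appendix B]{DMMV}. It expresses the coefficient of $q^x$, for $x>0$, as a sum over the polar terms $c_0q^{-y_0}$ and the integers $k\geq1$ of
\[
2\pi c_0\,H_k\cdot(y_0/x)^{\nu_j/2}\,I_{\nu_j}\big(4\pi\sqrt{xy_0}/k\big).
\]
Here $I_\nu$ is the modified Bessel function and $H_k$ is a normalized Kloosterman sum, bounded independently of $k$ and $x$. For a coefficient in the component $b$ and a polar term in the component $b_0$, the number $H_1$ is $\exp(\pm\pi i\,bb_0/N)$ times a nonzero constant depending only on $j$ and $N$.

Put $x=d-r^2/4N$ and $\theta=4\pi\sqrt{xy}$. The number $c_j(m^2d,mr)$ is the coefficient of $q^{m^2x}$ in the component $b\equiv mr \pmod{2N}$. The term with $y_0=y$ and $k=1$ has the largest exponential rate. Hence there are constants $C_j\neq0$ and $\theta'<\theta$ such that
\[
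m^jc_j(m^2d,mr)=(-1)^{mr}C_j\,c_j(-1,N)\,m^{-23/2}I_{\nu_j}(\theta m)+O(\exp(\theta' m))
\]
as $m\to\infty$. Bessel functions of half-integral order are elementary:
\[
I_{\nu_j}(z)=\frac{\exp(z)}{\sqrt{2\pi z}}\,Q_j(1/z)+O(\exp(-z)),\qquad
Q_j(t)=\sum_{a=0}^{j+11}\frac{(j+11+a)!}{a!\,(j+11-a)!}\Big(-\frac t2\Big)^a .
\]
The hypothesis now shows that $\sum_jC_jc_j(-1,N)Q_j(1/\theta m)$ decays exponentially in $m$. It is a polynomial in $1/m$, so it is the zero polynomial. The $Q_j$ have distinct degrees, and the lemma follows.
\end{proof}

\section{A positive cycle on \texorpdfstring{$M\times M$}{M x M}}
In this section we prove Theorem \ref{main1}. We first find explicit elements of the algebra $\cR$, and then combine them into a positive class.

\subsection{Classes supported on chains of rational curves}

\begin{proposition}\label{key}
We have $\kappa(\cH_{2n}^K)\subset\cR$.
\end{proposition}
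\begin{proof}
Let $\beta\in\rH_2(M,\ZZ)$ be primitive and a positive multiple of an ample class. By Lemma \ref{span}, it suffices to prove that
\begin{equation}\label{goal}
\kappa(z_{2n}(\beta))\in\operatorname{Span}\{\id,\ \Omega_{\beta},\ \Omega_{2\beta},\ \Omega_{3\beta},\dots\}.
\end{equation}
This statement is invariant under deformation of $(M,\beta)$. By Eichler's criterion and Markman's results on monodromy \cite[Sections 7 and 9]{Mar}, the deformation class of such a pair is determined by $(\beta,\beta)$ and the class of $\pm\beta$ in the discriminant group; see also \cite[Section 1.3]{Ob2}. So we may assume that
\[
M=S^{[n]},\qquad \beta=W+dF+rC,\qquad 4(n-1)d>r^2 .
\]

Let $\Gamma\in\cE$ be orthogonal to the right-hand side of \eqref{goal}. We must show that it is orthogonal to $\kappa(z_{2n}(\beta))$. All classes in \eqref{goal} are $G_\beta$-invariant by Lemma \ref{invariance}, so we may replace $\Gamma$ by its projection to $\cE^{G_\beta}$. Then $\Gamma$ has degree $4n$, and by \eqref{zonal} it is a finite sum
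\[
\Gamma=\sum_j u_j(z_j(\beta))
\]
with $G$-equivariant maps $u_j:\cH_j\to\cE$. For $j\neq 2n$, the image of $u_j$ is orthogonal to that of $\kappa$ by Schur's lemma. So it is enough to prove that $u_{2n}=0$.

We have $\Tr\circ\, u_j=0$ for $j>0$ by Schur's lemma, and then for $j=0$ because $\Tr\Gamma=\langle\id,\Gamma\rangle=0$. Write
\[
\phi_j=\Phi(u_j(F^j))=\sum_{a,b} c_j(a,b)q^ap^b .
\]
By Corollary \ref{jacobi}, $\Delta\phi_j$ is a weak Jacobi form of weight $2-j$ and index $n-1$.

Let $\beta_m=W+m^2dF+mrC=t_m(m\beta)$, and let $u_j^*:\cE\to\cH_j$ be the adjoint of $u_j$. By Lemma \ref{invariance} and \eqref{zonal}, $u_j^*\Omega_{\beta_m}$ is a multiple of $z_j(\beta_m)$. We find the multiple by pairing with $F^j$. Since $(z_j(\beta_m),F^j)=(\beta_m,F)^j=1$, we get
\[
(-1)^{mr}u_j^*\Omega_{\beta_m}=c_j(m^2d,mr)\,z_j(\beta_m)=m^jc_j(m^2d,mr)\,t_mz_j(\beta).
\]
Therefore
\begin{equation}\label{sum}
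(-1)^{mr}\langle\Omega_{\beta_m},t_m\cdot\Gamma\rangle
=\sum_j(z_j(\beta),z_j(\beta))\,m^jc_j(m^2d,mr).
\end{equation}
As $\langle\Omega_{m\beta},\Gamma\rangle=0$ for all $m$, Theorem \ref{oberdieck}(3) and induction on $m$ show that \eqref{sum} vanishes for all $m\geq 1$. Lemma \ref{bessel}, applied to the forms $(z_j(\beta),z_j(\beta))\phi_j$, gives
\begin{equation}\label{polar}
c_{2n}(-1,n-1)=0 .
\end{equation}

By Witt's theorem, $D'$ is conjugate to $D$ under $G$. The $(-2n)$-eigenspace of $D$ on $\cE$ is the line $\operatorname{Hom}(\rH^{4n}(M),\rH^0(M))$, so that of $D'$ is also a line. It contains $u_{2n}(F^{2n})$ and
\[
\kappa(F^{2n})=(-1)^n(n!)^{-2}\,F^n\otimes F^n\neq 0 .
\]
As $\cH_{2n}$ is irreducible, $u_{2n}=c\kappa$ for some $c\in\CC$. By Theorem \ref{oberdieck}(4),
\[
\phi_{2n}=-c\,(n!)^{-2}\,\Theta^{2n-2}/\Delta .
\]
The coefficient of $q^{-1}p^{n-1}$ in $\Theta^{2n-2}/\Delta$ is $1$. So \eqref{polar} gives $c=0$.
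\end{proof}

Let $s$ be the isometry of $\tH$ which is $1$ on $\NS$ and $-1$ on $\tH_{\rm tr}$. It acts on $\cH_n$, and so defines an element $s\in\End(\cH_n)\subset\cE$.

Consider the real subspace $\Lambda\subset\tH_{\rm tr}$ of vectors
\begin{equation}\label{eta}
\eta=te+\tau+i\rho+\bar tf ,
\end{equation}
where $t\in\CC$, $\tau\in\rH^2_{\rm tr}$ is real of type $(1,1)$, and $\rho\in\CC\sigma\oplus\CC\bar\sigma$ is real. We have
\[
(\eta,\eta)=-2|t|^2+(\tau,\tau)-(\rho,\rho).
\]
Since $\tau$ is orthogonal to $h$, the space $\Lambda$ is a negative definite real form of $\tH_{\rm tr}$. In particular the compact group $\SO(\Lambda)$ is Zariski dense in $K$. All integrals over spheres below use the invariant probability measure.

\begin{lemma}\label{sign}
The class $s$ belongs to $\cR$.
\end{lemma}
\begin{proof}
Choose a positive definite real form $\Lambda'$ of the complex quadratic space $\NS$, and put
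\[
\Sigma=\{\xi+\eta\mid \xi\in\Lambda',\ \eta\in\Lambda,\ (\xi,\xi)=1,\ (\eta,\eta)=-1\}.
\]
This product of spheres consists of isotropic vectors, and $\CC^*\Sigma$ is Zariski dense in the isotropic cone. The vector $\int_\Sigma\gamma^{2n}d\gamma$ lies in $\cH_{2n}^K$. By Proposition \ref{key}, the endomorphism
\[
B(w)=\int_\Sigma(\gamma^n,w)\,\gamma^n\,d\gamma
\]
of $\cH_n$ belongs to $\cR$. It commutes with $s$, because $s$ preserves $\Sigma$ and its measure.

Let $*$ be complex conjugation with respect to the positive definite real form $\Lambda'\oplus i\Lambda$ of $\tH$. Then $(w_1,w_2^*)$ is a Hermitian inner product on $\cH_n$, for which $s$ is a unitary involution. For $\gamma\in\Sigma$ we have $s\gamma=\gamma^*$. Hence, for $w\neq0$,
\[
(Bsw,w^*)=\int_\Sigma|(\gamma^n,w^*)|^2\,d\gamma>0,
\]
where the inequality is strict by the density of $\CC^*\Sigma$.

So $B$ is positive definite on the $(+1)$-eigenspace of $s$ and negative definite on the $(-1)$-eigenspace. Choose a polynomial $P$ with $P(0)=0$ which sends each eigenvalue of $B$ on $\cH_n$ to its sign. Then $s=P(B)\in\cR$.
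\end{proof}

\subsection{Positivity}
The next lemma is a variant of the Wirtinger-type inequality used by Verbitsky \cite{Ve1} to study trianalytic subvarieties.

\begin{lemma}\label{wirtinger}
Let $X$ be a compact manifold with a hyperk\"ahler metric, and let $\omega_I,\omega_J,\omega_K$ be its three K\"ahler forms. Let $V\subset (X,I)$ be a subvariety of dimension $a$. Then
\[
\int_V(\omega_I+i\epsilon\,\omega_J)^a>0\qquad\text{for }0\leq\epsilon<1 .
\]
\end{lemma}
\begin{proof}
The form $\omega_J+i\omega_K$ has type $(2,0)$ for $I$. Its value on two unit vectors $u,u'$ has modulus at most $1$, because $Ju$ and $Ku$ are orthonormal. At a smooth point of $V$, the normal form of a complex skew-symmetric matrix gives unitary coordinates on the tangent space of $V$ in which
\[
\omega_I=\frac i2\sum_{k=1}^a dz_k\wedge d\bar z_k,\qquad
\omega_J=\sum_{k=1}^{\lfloor a/2\rfloor}b_k\operatorname{Re}(dz_{2k-1}\wedge dz_{2k}),\qquad 0\leq b_k\leq1 .
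\]
On $\CC^2$, the standard K\"ahler form and $\operatorname{Re}(dz_1\wedge dz_2)$ have the same square, and their product is zero. Hence, on $V$,
\[
(\omega_I+i\epsilon\,\omega_J)^a=\prod_k(1-\epsilon^2b_k^2)\cdot\omega_I^a ,
\]
which is a positive volume form.
\end{proof}

\begin{proposition}\label{positive}
There is a class $\Pi\in\cR$ such that $\int_V\Pi>0$ for every subvariety $V\subset M\times M$ of dimension $2n$.
\end{proposition}
\begin{proof}
Let $\eta$ run over the sphere $(\eta,\eta)=-(h,h)$ in $\Lambda$. The vectors $h\pm\eta$ are isotropic, and $\int(h+\eta)^{2n}d\eta\in\cH_{2n}^K$. By Proposition \ref{key} and Lemma \ref{sign}, the class
\begin{align*}
\Pi&=(-1)^n(2n)!\;s\circ\kappa\Big(\int(h+\eta)^{2n}d\eta\Big)\\
&=(-1)^n(2n)!\int\mu((h+\eta)^n)^\vee\otimes\mu((h-\eta)^n)\,d\eta
\end{align*}
belongs to $\cR$. Write $\eta$ as in \eqref{eta}. We discard the locus $t=0$, which has measure zero. Put $\lambda_\pm=h\pm(\tau+i\rho)$. By \eqref{exp}, the last integrand is
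\[
t^n\exp(-\lambda_+/t)\otimes(-t)^n\exp(-\lambda_-/t).
\]
Since $\Pi$ has degree $4n$, we may keep only the part of that degree. This gives
\begin{equation}\label{Pi}
\Pi=\int(\lambda_+\otimes1+1\otimes\lambda_-)^{2n}\,d\eta .
\end{equation}

Fix $\eta$ with $t\neq0$. Then
\begin{equation}\label{ineq}
(h\pm\tau,h\pm\tau)=(\rho,\rho)+2|t|^2>(\rho,\rho)\geq0 .
\end{equation}
As $(h\pm\tau,h)>0$, the classes $h\pm\tau$ lie in the positive cone. They have the same degree as $h$ on every curve, because $\tau\in\rH^2_{\rm tr}$. By the theorem of Huybrechts and Boucksom \cite{Hu,Bo}, a class in the positive cone which is positive on all rational curves is K\"ahler. So $h\pm\tau$ are K\"ahler classes.

By Yau's theorem, $M$ has hyperk\"ahler metrics with $[\omega_I^\pm]=h\pm\tau$. The class $[\omega_J^\pm]$ lies in the real plane underlying $\CC\sigma\oplus\CC\bar\sigma$ and has the same square as $[\omega_I^\pm]$. After rotating $J$ and $K$ for each metric, \eqref{ineq} allows us to write $\pm\rho=\epsilon[\omega_J^\pm]$, with the same $0\leq\epsilon<1$ for both signs. For the product hyperk\"ahler metric on $M\times M$ we then have
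\[
\lambda_+\otimes1+1\otimes\lambda_-=[\omega_I+i\epsilon\,\omega_J].
\]
By Lemma \ref{wirtinger}, the integrand of \eqref{Pi} has positive degree on $V$. Hence so does $\Pi$.
\end{proof}

We now obtain Theorem \ref{main1} in the following form.

\begin{theorem}\label{bezout}
There is an $\ell$ such that $R_\ell$ meets every subvariety of $M\times M$ of dimension at least $2n$. On the other hand, if $a,a'\geq 0$ and $a+a'<2n$, there are subvarieties $V,V'\subset M$ of dimensions $a,a'$ such that no point of $V$ is rationally equivalent to a point of $V'$.
\end{theorem}
\begin{proof}
The class $\Pi$ is a linear combination of the classes of finitely many subvarieties, all contained in some $R_\ell$. It has degree zero on any $2n$-dimensional subvariety disjoint from $R_\ell$. By Proposition \ref{positive}, there is no such subvariety. A subvariety of larger dimension contains one of dimension $2n$, so the first assertion follows.

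The set $\{(x,y)\mid [x]=[y]\}$ is a countable union of subvarieties of $M\times M$. By Mumford's theorem \cite[Proposition 10.24]{Vo1}, they are isotropic for the symplectic form $pr_1^*\sigma-pr_2^*\sigma$. So they have dimension at most $2n$. Let $V$ and $V'$ be components of very general complete intersections of very ample divisors. Then $V\times V'$ lies in the intersection of $4n-a-a'>2n$ very general members of base point free linear systems, and therefore avoids all these subvarieties.
\end{proof}

\section{The filtration on \texorpdfstring{$\CH_0(M)$}{CH0(M)}}\label{filtration}

\subsection{Orbits under rational equivalence}
\begin{proof}[Proof of Theorem \ref{main2}]
(1) Let $x\in\rS_iM$, and choose a subvariety $V\subset O_x$ of dimension $n-i$. By Theorem \ref{main1}, every subvariety of dimension $n+i$ contains a point rationally equivalent to a point of $V$, hence to $x$. Conversely, if $\dim O_x<n-i$, then a very general complete intersection of codimension $n-i$ avoids the countably many components of $O_x$.

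(2) If $x\in\rS_iM$, then $O_x$ meets $Y$ by (1). The other inclusion holds because $\rS_iM$ is a union of orbits.

(3) This is (2) with $i=0$.

(4) Let $Z$ be a constant cycle Lagrangian. The closed set $pr_2(R_\ell\cap(Z\times M))$ is contained in a single orbit. For $\Gamma\in\cR$, the class $\Gamma([Z])$ is represented by an $n$-cycle with complex coefficients supported on such a set. Thus
\begin{equation}\label{stable}
\cR\cdot[Z]\subset\operatorname{Span}\{[Z']\mid Z'\text{ is a constant cycle Lagrangian}\}.
\end{equation}
Write $\Pi([Z])=\sum_ka_k[Z_k]$ accordingly. For any subvariety $V$ of dimension $n$,
\[
\sum_ka_k\,[Z_k]\cdot[V]=\int_{Z\times V}\Pi>0 .
\]
So $V$ meets $\bigcup_kZ_k$.
\end{proof}

\subsection{Classes of constant cycle Lagrangians}
Call $x\in\rH^{2n}(M,\QQ)$ a \emph{Lagrangian class} if $x\cup\sigma=0$. The class of a constant cycle Lagrangian has this property by Mumford's theorem. Voisin \cite{Vo3} raised the question of whether constant cycle Lagrangians span all such classes. We have the following partial answer.

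\begin{proposition}\label{classes}
Suppose that $M$ contains a constant cycle Lagrangian $Z$. Then every Lagrangian class in the subring generated by $\rH^2(M)$ is a rational linear combination of classes of constant cycle Lagrangians.
\end{proposition}
\begin{proof}
Let $x$ be a Lagrangian class. The kernel of cup product with $x$ on $\rH^2(M)$ is defined over $\QQ$ and contains $\sigma$, so it contains $\rH^2_{\rm tr}$. By Lemma \ref{sl2}, $x$ is $K$-invariant. In view of \eqref{stable} and Proposition \ref{key}, it suffices to show that the inclusion
\[
\kappa(\cH_{2n}^K)\cdot[Z]\subset\mu(\cH_n^K)
\]
is an equality.

The orthogonal projection of $[Z]$ to $\mu(\cH_n)$ is $\mu(w)$ for some $w\in\cH_n^K$, and $w\neq0$ because $h^n\cdot[Z]>0$. Let $w'\in\cH_n^K$ be such that $\mu(w')$ is orthogonal to the left-hand side. The linear form $a\mapsto(\kappa(a)\mu(w),\mu(w'))_M$ on $\cH_{2n}$ is $K$-invariant and vanishes on $\cH_{2n}^K$, so it is zero. Evaluating it at $\gamma^{2n}$ gives $(\gamma^n,w)(\gamma^n,w')=0$ for all isotropic $\gamma$. The isotropic cone is irreducible, so $w'=0$.
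\end{proof}

\section{Surfaces on double EPW sextics}\label{EPW}
In this section we prove Theorem \ref{main3}. Let $V_6$ be a vector space of dimension $6$, and let $A\subset\bigwedge^3V_6$ be Lagrangian for the wedge pairing. The spaces $\cF_v=v\wedge\bigwedge^2V_6$ are the fibres of a Lagrangian subbundle $\cF\subset\bigwedge^3V_6\otimes\cO$ on $\PP(V_6)$, of rank $10$ and determinant $\cO(-6)$. Put
\[
Y_A^{\geq k}=\{[v]\in\PP(V_6)\mid\dim(A\cap\cF_v)\geq k\}.
\]
A smooth double EPW sextic is O'Grady's double cover $\tY_A\to Y_A^{\geq1}$, where $A$ contains no decomposable vector and $Y_A^{\geq3}=\emptyset$ \cite{OG}. The fixed locus $Z$ of the covering involution is the preimage of $Y_A^{\geq2}$. The dual double EPW sextics of \cite{Zh} are of this form, with $V_6^\vee$ in place of $V_6$.

The next statement is close in spirit to the results on symmetric maps of constant rank in \cite{IL,Gr}. Those require an ampleness hypothesis, and we argue directly instead.

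\begin{proposition}\label{nosurface}
For any Lagrangian $A$, the set $Y_A^{\geq1}\setminus Y_A^{\geq2}$ contains no projective surface.
\end{proposition}
\begin{proof}
Suppose that it contains one. Let $T$ be a resolution of this surface, and pull back $\cF$ to $T$. Choose a Lagrangian complement of $A$, so that $\bigwedge^3V_6=A\oplus A^\vee$.

The projection $\cF\to A^\vee\otimes\cO_T$ has constant rank $9$. Its kernel is a line subbundle $\cK\subset A\otimes\cO_T$. Since $\cF$ is isotropic, its image is the annihilator $\cK^\perp$. Taking determinants gives
\[
\cO_T(-6)\cong\cK\otimes\det\cK^\perp\cong\cK^{\otimes2}.
\]
Thus $\cK^{-1}$ is nef and big, and $\rH^1(T,\cK)=0$ by Kawamata--Viehweg vanishing.

Put $\mathcal Q=(A\otimes\cO_T)/\cK=(\cK^\perp)^\vee$. The other projection $\cF\to A\otimes\cO_T$ induces a map
\[
\varphi:\cK^\perp\cong\cF/\cK\longrightarrow \mathcal Q .
\]
It is symmetric because $\cF$ is isotropic, so it is a section of $\Sym^2\mathcal Q$. Consider the exact sequence
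\[
0\to A\otimes\cK\to\Sym^2A\otimes\cO_T\to\Sym^2\mathcal Q\to0 .
\]
Since $\rH^1(T,\cK)=0$, the section $\varphi$ lifts to a constant symmetric map $\varphi_0:A^\vee\to A$.

Let $A'\subset\bigwedge^3V_6$ be the graph of $\varphi_0$, which has dimension $10$. For $[v]$ on the surface and $\xi\in\cK_v^\perp$, the vector $(\varphi_0(\xi),\xi)$ lies in $\cF_v+\cK_v=\cF_v$. Hence $\dim(A'\cap\cF_v)\geq9$. For two distinct points $[v],[v']$ of the surface, this gives $\dim(\cF_v\cap\cF_{v'})\geq8$. But $\cF_v\cap\cF_{v'}=v\wedge v'\wedge V_6$ has dimension $4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The double cover is finite. So a surface in $\tY_A$ disjoint from $Z$ would map onto a projective surface in $Y_A^{\geq1}\setminus Y_A^{\geq2}$, contradicting Proposition \ref{nosurface}.

For the constant cycle property, put $\tY_A$ in a family of smooth double EPW sextics over a smooth irreducible base dominating the Lagrangian Grassmannian. The relative fixed locus is smooth over the base, so every component of its fibre square dominates the base. In this fibre square, the pairs which are rationally equivalent in their fourfold form a countable union of closed subsets. By \cite[Theorem 1.1]{Zh}, this union contains a dense open subset. It therefore contains every component.
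\end{proof}

For $n=2$ we have $\rH^4(M)=\Sym^2\rH^2(M)$. So Proposition \ref{classes} and Theorem \ref{main3} give:

\begin{corollary}
On every smooth double EPW sextic, the classes of constant cycle surfaces span the space of Lagrangian classes.
\end{corollary}

\end{document}
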